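\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title[Incidences in frequency space and sum-product]{Incidences in frequency space and the sum-product exponent $4/3$ in $\F_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\max(|A+A|,|AA|)\gtrsim\min(|A|^{4/3}/\log|A|,\ (p|A|)^{1/2})$ for subsets $A$ of a prime field $\F_p$. The exponent $4/3$ is the one Solymosi obtained over the reals. The bound is sharp up to a constant for $|A|\ge p^{3/5}(\log p)^{6/5}$, which extends Garaev's range $|A|\ge p^{2/3}$. The proof applies the Szemer\'edi--Trotter theorem to the Fourier spectrum of a majorant of $A$. As an application, we prove a Balog--Wooley decomposition that is sharp in the same range. On the real line, the method shows that the sharp sum-product inequality of Fu and Ren extends from dimension $s\ge\frac23$ to every $s>\frac12$, provided the sumset has upper box dimension at most $(5s-1)/3$.
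\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be an odd prime. For a set $A$ in $\F_p^\times$ or in $\R$, we write $A+A$, $A-A$, $AA$ and $A/A$ for its sets of sums, differences, products and quotients.

\begin{defn}
For $A\subset\F_p^\times$, the additive energy $E^+(A)$ is the number of solutions of $a+b=c+d$ in $A$, and the multiplicative energy $E^\times(A)$ is the number of solutions of $ab=cd$ in $A$.
\end{defn}

The sum-product problem asks how small $A+A$ and $AA$ can both be, once the size of $A$ is given. The first nontrivial answer in $\F_p$ is due to Bourgain, Katz and Tao \cite{BKT}. For large sets, Garaev \cite{Ga} used Fourier analysis to prove
\begin{equation}\label{eq:garaev}
\max(|A+A|,|AA|)\gtrsim\min\big(|A|^2p^{-1/2},\ (p|A|)^{1/2}\big),
\end{equation}
which is sharp for $|A|\ge p^{2/3}$. Fu and Ren \cite[Corollary 1.8]{FR} deduced the Euclidean form of \eqref{eq:garaev} from their incidence estimate for $\delta$-tubes. There $\delta^{-1}$ takes the place of $p$, and the result is sharp for sets of dimension $s\ge\frac23$.

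For smaller sets, Roche-Newton, Rudnev and Shkredov \cite{RRS} obtained the exponent $\frac65$ when $|A|<p^{5/8}$, and Mohammadi and Stevens \cite{MS} obtained $\frac54$ when $|A|\lesssim p^{1/2}$. Sharp incidence theorems are now known in both settings: the Furstenberg set estimate of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW}, and the Szemer\'edi--Trotter theorem in $\F_p^2$ (see Lewko \cite{Lew} and Miao--Xie \cite{MX}). Through the argument of Elekes \cite{El}, they replace the first term in \eqref{eq:garaev} by $|A|^{5/4}$. This leaves the threshold $\frac23$ unchanged.

For finite sets of reals, the Szemer\'edi--Trotter theorem is known to give somewhat more, for example the exponent $\frac{14}{11}$ in \cite{So1}. Solymosi \cite{So2} reached $\frac43$ by a different route. He proved $E^\times(A)\lesssim|A+A|^2\log|A|$ by ordering the lines through the origin. The extension to $\mathbb C$ in \cite{KR} and the small gains over $\frac43$ that began with \cite{KS} also use the order or the topology of the field, which $\F_p$ does not have.

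Our main theorem reaches Solymosi's exponent in $\F_p$ and lowers the threshold from $\frac23$ to $\frac35$.

\begin{theorem}\label{main}
Let $A\subset\F_p^\times$ have $n\ge2$ elements, and let $L=\min(|A+A|,|A-A|)$. Then
\begin{equation}\label{eq:tradeoff}
\min(|AA|,|A/A|)\gtrsim\min\left(\frac{n^4}{L^2\log^3n},\ \frac{pn}{L}\right).
\end{equation}
In particular,
\begin{equation}\label{eq:max}
\max(|A+A|,|AA|)\gtrsim\min\left(\frac{n^{4/3}}{\log n},\ (pn)^{1/2}\right).
\end{equation}
Up to absolute constants, \eqref{eq:tradeoff} is sharp for $n\le L\le n^3/(p\log^3n)$, and \eqref{eq:max} is sharp for $n\ge p^{3/5}(\log p)^{6/5}$.
\end{theorem}

It comes from the following energy estimate, which is Solymosi's inequality with the extra term that a finite field requires.

\begin{theorem}\label{energy}
With $A$, $n$ and $L$ as in Theorem \ref{main},
\[
E^\times(A)\lesssim L^2\log^3n+\frac{Ln^3}{p}.
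\]
\end{theorem}

One application concerns the decomposition of Balog and Wooley \cite{BW}, who showed that every set splits into a part with small additive energy and a part with small multiplicative energy. In $\F_p$, Rudnev, Shkredov and Stevens \cite{RSS} obtained the exponent $\frac{14}5$ for $|A|\le p^{5/8}$.

\begin{corollary}\label{cor:BW}
Every $A\subset\F_p^\times$ with $n\ge2$ elements has a partition $A=B\sqcup C$ with
\[
\max\big(E^+(B),E^\times(C)\big)\lesssim n^{8/3}\log n+n^{7/2}p^{-1/2}.
\]
This is sharp up to a constant for $n\ge p^{3/5}(\log p)^{6/5}$.
\end{corollary}

The method also gives a sharp result on the real line. In terms of exponents, the inequality of Fu and Ren says that the dimensions of $A+A$ and $AA$ add up to at least $1+s$ when $s\ge\frac23$. For $\frac12<s<\frac23$, the bounds we know of fall short of this even when $A+A$ has dimension $s$. In that case \cite{RW} gives the exponent $\frac{3s}2$ for $A/A$, and Demeter and O'Regan \cite{DO1} give $2-2s$.

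\begin{theorem}\label{real}
Let $\frac12<s\le\sigma\le1$, and let $A\subset\R$ be a bounded Borel set with $\dim_HA\ge s$. Suppose that $A+A$ or $A-A$ has upper box dimension at most $\sigma$. Then
\[
\min\big(\dim_H(AA),\dim_H(A/A)\big)\ge\min(1+s-\sigma,\ 6s-4\sigma).
\]
This is sharp when $\sigma\le(5s-1)/3$.
\end{theorem}

\textit{Remark.} Theorem \ref{real} is weaker than the full Euclidean analogue of Theorem \ref{main}, which would have $4s-2\sigma$ in place of $6s-4\sigma$. In particular, we do not improve the known bounds \cite{RW,DO1,CO} for the larger of the dimensions of $A+A$ and $AA$. The difficulty is that Theorem \ref{fourth} below fails for $\delta$-tubes, because of bundles like those in \cite[Section 2.1]{FR}.

Here is the idea of the proof. A small sumset gives a function $f\ge1_A$ whose Fourier transform is small in $L^{4/3}$. By Gauss sums, the multiplicative energy of $|f|^2$ equals a main term plus a weighted count of the solutions of
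\begin{equation}\label{eq:diff}
(\xi_1-\eta_1)(\xi_2-\eta_2)=(\xi_3-\eta_3)(\xi_4-\eta_4)
\end{equation}
in the frequencies of $f$. This count is controlled by collinear triples in a grid of frequencies.

Several ingredients are known. Duality through Gauss sums goes back to P\'olya and Vinogradov. Collinear triples were used for sum-product estimates by Elekes and Ruzsa \cite{ER}. For sets of reals, the solutions of \eqref{eq:diff} were counted in \cite{RR} and, using Szemer\'edi--Trotter, in \cite{MRS}. Shkredov \cite{Sh} studied the multiplicative energy of the spectrum by incidence methods. The new step is to apply the count \eqref{eq:diff}, with its expected value removed, to the square of a majorant of $A$.

Section 2 contains the examples that prove sharpness. Section 3 has the incidence estimates, first for lines in $\F_p^2$ and then for $\delta$-tubes. In Section 4 we apply them in frequency space, and in Section 5 we deduce the results above. The Appendix includes a proof of the Szemer\'edi--Trotter theorem in $\F_p^2$, so the prime field results are self-contained.

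\vspace{4mm}
\noindent
\textbf{Notation.} The relation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. In $\F_p$ the constant $C$ is absolute. In $\R$ it may depend on $\eps$ and on the other fixed data, but not on the scale. Logarithms are to base $2$.

Multiplicative characters of $\F_p$ are denoted by $\chi$, with $\chi(0)=0$, and $\chi_0$ is the principal character. For a function $B$ of $\chi$, put
\[
\|B\|_*=\Big(\frac1{p-1}\sum_{\chi\ne\chi_0}|B(\chi)|^4\Big)^{1/4}.
\]
For $h:\F_p^\times\to\mathbb C$, put $\Var(h)=\min_{c\in\mathbb C}\sum_r|h(r)-c|^2$. The minimum is attained at the mean of $h$. The Fourier transform on $\F_p$ is $\hat f(\xi)=\sum_xf(x)e^{-2\pi ix\xi/p}$, and $\calL_r$ is the set of the $p$ lines of slope $r$ in $\F_p^2$. In $\R^2$, the closed $\Delta$-neighborhood of a line $\ell$ is $\ell^{(\Delta)}$.

\section{Constructions}
Both examples intersect an additively structured set with a multiplicatively structured one. The first is the standard example, see \cite{Ga}, and the second is its fractal counterpart.

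\subsection{Construction 1}
Let $2\le n\le M\le p-1$ be integers. Put $I=\{1,\dots,M\}$ and $G=\{g,g^2,\dots,g^{M'}\}$, where $g$ is a primitive root and $M'=\lceil(p-1)n/M\rceil\le p-1$. The average of $|I\cap\lambda G|$ over $\lambda\in\F_p^\times$ is $MM'/(p-1)\ge n$. So some $I\cap\lambda G$ contains a set $A$ with $n$ elements, and
\[
|A\pm A|\le2M,\qquad |AA|,\ |A/A|\le2M'\lesssim pn/M.
\]
This matches the second term in \eqref{eq:tradeoff}.

Now take $M=\lfloor(pn)^{1/2}\rfloor$. All four sets then have size $\lesssim(pn)^{1/2}$, which matches the second term in \eqref{eq:max}. In any partition of this $A$ into two parts, one part has at least $n/2$ elements. By Cauchy--Schwarz, both energies of that part are $\gtrsim n^{7/2}p^{-1/2}$. This matches the second term in Corollary \ref{cor:BW}.

\subsection{Construction 2}
For $0<\alpha\le1$, let $K_\alpha\subset[0,1]$ be the set of numbers whose binary digits vanish outside the positions $\bigcup_{j\ge1}(j^2,j^2+\alpha(2j+1)]$. These positions have density $\alpha$, so $\dim_HK_\alpha=\alpha$. A block of $b$ digits produces at most $2^{b+1}$ sums or differences, so $K_\alpha\pm K_\alpha$ has upper box dimension $\alpha$.

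Let $s<\sigma$ and $1+s-\sigma<\alpha\le1$. The set $\ln(1+K_\sigma)\times K_\alpha$ has Hausdorff dimension greater than $1+s$. By Marstrand's slicing theorem \cite[Chapter 10]{Ma}, some line $x=\theta y+\beta$ with $\theta\ne0$ meets it in a set of dimension at least $s$. Then
\[
A=(1+K_\sigma)\cap\exp(\theta K_\alpha+\beta)
\]
satisfies the hypotheses of Theorem \ref{real}, while $AA$ and $A/A$ have dimension at most $\alpha$. So the bound $1+s-\sigma$ cannot be increased. For $\sigma=s$ this bound is $1$, and there is nothing to construct.

\section{Combinatorial upper bounds}

\subsection{Lines in $\F_p^2$}
We start from the Szemer\'edi--Trotter theorem in prime fields.

\begin{theorem}[\cite{Lew,MX}]\label{ST}
The number of incidences between $m$ points and $M$ lines in $\F_p^2$ is
\[
\lesssim(mM)^{2/3}+m+M+\frac{mM}p.
\]
\end{theorem}

For nonempty $X\subset\F_p$, put $\lambda_X=\log(2p/|X|)\ge1$. The goal of this subsection is the following fourth moment estimate. It holds for sets of all sizes and has no main term.

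\begin{theorem}\label{fourth}
Let $u,v:\F_p\to\mathbb C$ satisfy $|u|\le1_X$ and $|v|\le1_Y$, where $X,Y$ are nonempty. Let $B(\chi)=\sum_{x,y}u(x)v(y)\chi(x-y)$. Then
\[
\|B\|_*^4\lesssim(\lambda_X\lambda_Y)^{1/2}|X|^3|Y|^3.
\]
\end{theorem}

The proof uses two lemmas. For a line $\ell$, let $k_X(\ell)$ be the number of points of $X\times X$ on $\ell$. Note that $k_X(\ell)\le|X|$ and $\sum_{\ell\in\calL_r}k_X(\ell)=|X|^2$ for every $r$. Put $\kappa_X=C_0\max(1,|X|^2/p)$, where $C_0\ge2$ is a large absolute constant.

\begin{lemma}\label{rich}
For every $k\ge\kappa_X$,
\begin{equation}\label{eq:rich}
\sum_{\ell:\,k_X(\ell)\ge k}k_X(\ell)^2\lesssim\frac{|X|^4}k,\qquad
\sum_{\ell:\,k_X(\ell)\ge k}k_X(\ell)^3\lesssim\lambda_X|X|^4.
\end{equation}
If $|X|^2\le p$, the second bound also holds for $k=2$.
\end{lemma}

\begin{proof}
Suppose $M$ lines have $k_X(\ell)\ge k$, where $\kappa_X\le k\le|X|$. Theorem \ref{ST} gives
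\[
kM\lesssim|X|^{4/3}M^{2/3}+|X|^2+M+|X|^2M/p.
\]
If $C_0$ is large, the last two terms are absorbed by the left side. Hence $M\lesssim|X|^4/k^3+|X|^2/k\lesssim|X|^4/k^3$. Summing over dyadic ranges gives \eqref{eq:rich}, since at most $\lambda_X$ such ranges lie between $\kappa_X$ and $|X|$. If $|X|^2\le p$, then $\kappa_X=C_0$, and at most $|X|^4$ lines have $2\le k_X(\ell)<C_0$.
\end{proof}

For $W:\F_p^2\to\mathbb C$ and $r\in\F_p^\times$, define
\[
W(\ell)=\sum_{z\in\ell}W(z),\qquad W_0(\ell)=W(\ell)-\frac1p\sum_{z\in\F_p^2}W(z),\qquad H_W(r)=\sum_{\ell\in\calL_r}|W_0(\ell)|^2.
\]

\begin{lemma}\label{variance}
If $|W|\le1_{X\times X}$, then $\sum_rH_W(r)\le p|X|^2$ and $\Var(H_W)\lesssim\lambda_X|X|^6$.
\end{lemma}

\begin{proof}
Let $W'$ be $W$ minus its mean over $\F_p^2$, so that $W_0(\ell)=W'(\ell)$. Each point lies on $p+1$ lines, and two distinct points lie on exactly one. Summing over all lines, we get
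\begin{equation}\label{eq:L2}
\sum_\ell|W_0(\ell)|^2=p\sum_z|W'(z)|^2+\Big|\sum_zW'(z)\Big|^2\le p|X|^2.
\end{equation}
This proves the first claim. For the second, there are two cases.

\textbf{Case 1.} $|X|^2\le p$. Up to a term independent of $r$, the quantity $H_W(r)$ is the sum of $W(z)\overline{W(z')}$ over pairs of distinct points on a common line of slope $r$. Therefore, by Cauchy--Schwarz and Lemma \ref{rich},
\[
\Var(H_W)\le\sum_r\Big(\sum_{\ell\in\calL_r,\ k_X(\ell)\ge2}k_X(\ell)^2\Big)^2\le|X|^2\sum_{\ell:\,k_X(\ell)\ge2}k_X(\ell)^3\lesssim\lambda_X|X|^6.
\]

\textbf{Case 2.} $|X|^2>p$. We have $|W_0(\ell)|\le k_X(\ell)+|X|^2/p$, so $\sum_{\ell\in\calL_r}|W_0(\ell)|\le2|X|^2$. By Cauchy--Schwarz,
\[
\Var(H_W)\le\sum_rH_W(r)^2\le2|X|^2\sum_\ell|W_0(\ell)|^3.
\]
Lines with $k_X(\ell)<\kappa_X$ have $|W_0(\ell)|\lesssim|X|^2/p$, so by \eqref{eq:L2} they contribute $\lesssim|X|^4$ to the last sum. The other lines have $|W_0(\ell)|\le2k_X(\ell)$, so by Lemma \ref{rich} they contribute $\lesssim\lambda_X|X|^4$.
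\end{proof}

\begin{proof}[Proof of Theorem \ref{fourth}]
Put $U(x,x')=\overline{u(x)}u(x')$ and $V(y,y')=\overline{v(y)}v(y')$. For $r\in\F_p^\times$, the condition $x'-y'=r(x-y)\ne0$ says that $(x,x')$ and $(y,y')$ are distinct points on a line of slope $r$. Hence
\[
|B(\chi)|^2=\sum_{r\in\F_p^\times}Q(r)\chi(r),\qquad\text{where}\quad Q(r)=\sum_{\ell\in\calL_r}\ \sum_{\substack{z,z'\in\ell\\ z\ne z'}}U(z)V(z').
\]
By Parseval's identity on $\F_p^\times$, we have $\|B\|_*^4=\Var(Q)$.

\textbf{Case 1.} $|X||Y|\ge p$. The difference $Q(r)-\sum_{\ell\in\calL_r}U_0(\ell)V_0(\ell)$ does not depend on $r$. So Cauchy--Schwarz and Lemma \ref{variance} give
\begin{align*}
\Var(Q)\le\sum_rH_U(r)H_V(r)&\le\frac{p|X|^2\cdot p|Y|^2}{p-1}+\Var(H_U)^{1/2}\Var(H_V)^{1/2}\\
&\lesssim(\lambda_X\lambda_Y)^{1/2}|X|^3|Y|^3.
\end{align*}

\textbf{Case 2.} $|X||Y|<p$. By symmetry we may assume $|X|\le|Y|$, so $|X|^2<p$. Put $k=C_0|Y|/|X|$ and note that $k\ge\kappa_Y$. We bound $|Q(r)|$ by the number of pairs of distinct points $z\in X\times X$, $z'\in Y\times Y$ on a common line $\ell\in\calL_r$. We split this number as $Q_1(r)+Q_2(r)+Q_3(r)$ according to the type of $\ell$.
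\begin{itemize}
\item $Q_1$ counts lines with $k_Y(\ell)<k$. Then $Q_1(r)\le k|X|^2$ and $\sum_rQ_1(r)\le|X|^2|Y|^2$. Thus $\sum_rQ_1(r)^2\lesssim|X|^3|Y|^3$.

\item $Q_2$ counts lines with $k_Y(\ell)\ge k$ and $k_X(\ell)=1$. Each $\calL_r$ has at most $|X|^2$ such lines. By Cauchy--Schwarz and Lemma \ref{rich},
\[
\sum_rQ_2(r)^2\le|X|^2\sum_{\ell:\,k_Y(\ell)\ge k}k_Y(\ell)^2\lesssim|X|^3|Y|^3.
\]

\item $Q_3$ counts lines with $k_Y(\ell)\ge k$ and $k_X(\ell)\ge2$. Since $\sum_{\ell\in\calL_r}(k_Xk_Y)^{1/2}\le|X||Y|$, two applications of Cauchy--Schwarz and Lemma \ref{rich} give
\[
\sum_rQ_3(r)^2\le|X||Y|\sum_{\ell:\,k_X\ge2,\ k_Y\ge k}(k_Xk_Y)^{3/2}\lesssim(\lambda_X\lambda_Y)^{1/2}|X|^3|Y|^3.
\]
\end{itemize}
Since $\Var(Q)\le\sum_r|Q(r)|^2$, the theorem follows.
\end{proof}

\subsection{Tubes in $\R^2$}
This subsection is needed only for Theorem \ref{real}. The analogue of Theorem \ref{fourth} for $\delta$-separated sets is false. If $X$ consists of two $\delta$-progressions with $\delta^{-1/2}$ terms each, at distance $1$ from each other, then \eqref{eq:diff} has $\gtrsim|X|^7$ solutions up to error $O(\delta)$ with all four differences of size $\sim1$. We therefore use a spacing condition from \cite{DO1}.

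\begin{defn}
A $\delta$-separated set $P\subset[0,1]^2$ is a rectangular $(\delta,t,K)$-set if every $a\times b$ rectangle with $a,b\ge\delta$, in any orientation, contains at most $K(ab/\delta^2)^{t/2}$ points of $P$.
\end{defn}

A $\delta$-tube will mean the $O(\delta)$-neighborhood of a line of bounded slope. Distances between lines are measured in slope and intercept. The next result is \cite[Theorem 1.5]{DO1}, with the dependence on constants from \cite[Theorem 4.4]{OWY}. It is stated in this form in \cite[Theorem 2.3]{DO2}.

\begin{theorem}\label{RKT}
Let $0<t\le1$ and $K,K'\ge1$. Let $P$ be a rectangular $(\delta,t,K)$-set, and let $\T$ be a $\delta$-separated set of $\delta$-tubes. Suppose each $z\in P$ has a set $\T(z)\subset\T$ of at least $M$ tubes through $z$, of which at most $K'(w/\delta)^t$ have slope in any interval of length $w\ge\delta$. Then for every $\eps>0$,
\[
|\T|\ge c_{\eps,t}\,\delta^\eps K^{-1}(K')^{-1/2}M^{3/2}\delta^{t/2}|P|.
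\]
\end{theorem}

From this we derive a bound for collinear triples. Fix $c>0$, and call a pair of points \emph{long} if their first coordinates differ by at least $c$. Let $\ell_{z,z'}$ be the line through $z$ and $z'$.

\begin{prop}\label{triples}
Let $0<t\le1$ and $C\ge1$, and let $Y$ be a rectangular $(\delta,t,C)$-set. Then for every $\eps>0$,
\[
\sum_{(z,z')\in Y^2\ \mathrm{long}}\big|Y\cap\ell_{z,z'}^{(C\delta)}\big|\lesssim\delta^{-t-\eps}|Y|.
\]
\end{prop}

\begin{proof}
In this proof, $\lessapprox$ hides a factor $C_\eps\delta^{-\eps}$ with $\eps$ arbitrarily small. For a line $\ell$ through a long pair, let
\[
\lambda(\ell)=\max\big\{(\delta/\Delta)^t\,|Y\cap\ell^{(\Delta)}|:\ \Delta=2^j\delta,\ j\ge0\big\}.
\]
Then $1\le\lambda(\ell)\le|Y|$, the maximum is attained at some $\Delta\lesssim1$, and
\begin{equation}\label{eq:fat}
|Y\cap\ell^{(w)}|\lesssim\lambda(\ell)(w/\delta)^t\qquad\text{for all }w\ge\delta.
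\end{equation}
Fix dyadic values of $\lambda$ and $\Delta/\delta$. Let $\Pi$ be the set of long pairs whose line has $\lambda(\ell)\in[\lambda,2\lambda)$, with the maximum attained at $\Delta$. By \eqref{eq:fat}, it is enough to show that
\begin{equation}\label{eq:pairs}
|\Pi|\lessapprox\delta^{-t}|Y|/\lambda.
\end{equation}
We may assume $\Pi\ne\emptyset$. If $\Delta\ge c/100$, then $\lambda\lesssim\delta^t|Y|\lesssim1$, and \eqref{eq:pairs} follows from $|\Pi|\le|Y|^2$. So assume $\Delta<c/100$, and put $H=(\Delta/\delta)^t$.

Choose a maximal $\Delta$-separated set of lines through pairs in $\Pi$, and thicken them to $\Delta$-tubes so that every pair in $\Pi$ lies in one of the tubes. Each tube $T$ contains $\sim\lambda H$ points of $Y$. Cut $[0,1]^2$ into $O(1)$ vertical strips of width at most $c/4$. For each $T$, choose a strip $V$ containing $\gtrsim\lambda H$ points of $Y\cap T$, and call a point of $Y\cap T$ \emph{remote} if its distance from $V$ is at least $c/4$. Every long pair in $T$ has a remote member. By pigeonholing, there is a family $\T$ of these tubes, all with the same $V$ and each with $\sim kH$ remote points, such that $0<k\lesssim\lambda$ and
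\begin{equation}\label{eq:PiT}
|\Pi|\lessapprox|\T|\,\lambda kH^2.
\end{equation}

For a square $q$ of the $\Delta$-grid, let $\T(q)$ be the set of $T\in\T$ that meet $Y\cap V\cap q$. The sets of remote points of the tubes in $\T(q)$ have bounded overlap. Consider the members of $\T(q)$ with slope in an interval of length $w\ge\Delta$. Inside $[0,1]^2$ they all lie in the $O(w)$-neighborhood of the axis of any one of them. By \eqref{eq:fat}, their number is
\begin{equation}\label{eq:dirs}
\lesssim\frac{\lambda(w/\delta)^t}{kH}=\frac\lambda k\Big(\frac w\Delta\Big)^t.
\end{equation}

The choice of $V$ gives $\sum_q|Y\cap q||\T(q)|\gtrsim\lambda H|\T|$. By pigeonholing again, there is a set $P$ of squares with $|Y\cap q|\sim\omega H$ and $|\T(q)|\sim M$ for all $q\in P$, such that
\begin{equation}\label{eq:inc}
\lambda|\T|\lessapprox\omega M|P|.
\end{equation}
The spacing condition on $Y$ shows that $\omega\lesssim1$ and that the centers of the squares in $P$ form a rectangular $(\Delta,t,O(1/\omega))$-set. By \eqref{eq:dirs}, Theorem \ref{RKT} applies at scale $\Delta$ and gives
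\[
\omega(k/\lambda)^{1/2}M^{3/2}\Delta^{t/2}|P|\lessapprox|\T|.
\]
Together with \eqref{eq:inc}, this yields $M\lessapprox\Delta^{-t}/(k\lambda)$. Also $\omega|P|\lesssim|Y|/H$. We insert both bounds into \eqref{eq:inc} and use \eqref{eq:PiT}:
\[
|\Pi|\lessapprox kH^2\cdot\frac{\Delta^{-t}}{k\lambda}\cdot\frac{|Y|}H=\frac{\delta^{-t}|Y|}\lambda.\qedhere
\]
\end{proof}

\section{Fourier analytic upper bounds}

\subsection{A majorant with small Fourier transform}
For $w:\F_p\to[0,\infty)$, put
\[
E^+(w)=\sum_{a+b=c+d}w(a)w(b)w(c)w(d)=\frac1p\sum_\xi|\hat w(\xi)|^4.
\]

\begin{defn}
For nonempty $A\subset\F_p$, let $1/N(A)$ be the minimum of $E^+(w)$ over all probability measures $w$ supported in $A$.
\end{defn}

The quantity $E^+(w)$ is the squared $\ell^2$ norm of a probability measure on $A+A$, and also of one on $A-A$. Hence
\begin{equation}\label{eq:N}
1\le N(A)\le\min(|A+A|,|A-A|)\le|A|^2.
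\end{equation}
As in potential theory, the minimizer provides a majorant of $A$.

\begin{lemma}\label{majorant}
Let $N=N(A)$. There is $f:\F_p\to[0,\infty)$ such that $f\ge1$ on $A$ and
\[
\max_\xi|\hat f(\xi)|\le N,\qquad\frac1p\sum_\xi|\hat f(\xi)|^2\le N,\qquad\frac1p\sum_\xi|\hat f(\xi)|^{4/3}=N^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $w$ be a minimizer, and put $h(x)=\sum_{b+c-d=x}w(b)w(c)w(d)$. For $a\in A$, the derivative of $E^+((1-\tau)w+\tau1_{\{a\}})$ at $\tau=0$ equals $4(h(a)-1/N)$. It is nonnegative by minimality. So $f=Nh$ is at least $1$ on $A$. The remaining claims follow from $|\hat f|=N|\hat w|^3$, $|\hat w|\le1$ and $p^{-1}\sum|\hat w|^4=1/N$.
\end{proof}

\subsection{The upper bound for $E^\times(A)$}
Squaring the majorant replaces its frequencies by their differences, which is the form that Theorem \ref{fourth} requires.

\begin{prop}\label{square}
Let $A\subset\F_p$ be nonempty and $N=N(A)$. There is $F:\F_p\to[0,\infty)$ with $F\ge1$ on $A$ and $\sum_xF(x)\le4N$, such that $S_F(\chi)=\sum_xF(x)\chi(x)$ satisfies
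\[
\|S_F\|_*^4\lesssim N^2\log^3(2N).
\]
\end{prop}

\begin{proof}
Take $f$ from Lemma \ref{majorant}. For $j\ge0$, put $t_j=2^{-j}N$ and $X_j=\{\xi:t_j/2<|\hat f(\xi)|\le t_j\}$. Let $J$ be the set of $j$ with $t_j\ge\frac14$ and $|X_j|\ge p/(8N)$. Then $|J|\lesssim\log(2N)$, and $\lambda_{X_j}\lesssim\log(2N)$ for $j\in J$. Define
\[
g(x)=\frac1p\sum_{j\in J}\sum_{\xi\in X_j}\hat f(\xi)e^{2\pi ix\xi/p}.
\]
The frequencies with $|\hat f(\xi)|<\frac14$ contribute at most $\frac14$ to $|f-g|$. The other omitted frequencies contribute at most $\sum_jt_j/(8N)=\frac14$. So $F=4|g|^2$ is at least $1$ on $A$, and $\sum_xF(x)\le4N$ by Parseval's identity.

For $\chi\ne\chi_0$ and every $\zeta\in\F_p$, including $\zeta=0$, we have $\sum_x\chi(x)e^{2\pi ix\zeta/p}=\overline\chi(\zeta)G(\chi)$. Here $G(\chi)$ is the Gauss sum, which has modulus $p^{1/2}$. Therefore
\[
|S_F(\chi)|=4p^{-3/2}\Big|\sum_{i,j\in J}\ \sum_{\xi\in X_i,\ \eta\in X_j}\hat f(\xi)\overline{\hat f(\eta)}\,\overline\chi(\xi-\eta)\Big|.
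\]
It follows that
\begin{align*}
\|S_F\|_*&\lesssim p^{-3/2}\log^{1/4}(2N)\Big(\sum_{j\in J}t_j|X_j|^{3/4}\Big)^2\\
&\le p^{-3/2}\log^{1/4}(2N)\,|J|^{1/2}\Big(\sum_{j\in J}t_j^{4/3}|X_j|\Big)^{3/2}\\
&\lesssim p^{-3/2}\log^{3/4}(2N)\,(pN^{1/3})^{3/2}=N^{1/2}\log^{3/4}(2N).
\end{align*}
In order, these three steps use the triangle inequality with Theorem \ref{fourth}, H\"older's inequality, and Lemma \ref{majorant}.
\end{proof}

\begin{theorem}\label{capacity}
Let $A\subset\F_p^\times$ be nonempty and $N=N(A)$. Then
\[
E^\times(A)\lesssim N^2\log^3(2N)+\frac{N|A|^3}p.
\]
\end{theorem}

\begin{proof}
Put $S(\chi)=\sum_{a\in A}\chi(a)$, so that $\|S\|_*^4\le E^\times(A)$. With $F$ from Proposition \ref{square}, orthogonality of characters and H\"older's inequality give
\begin{align*}
E^\times(A)\le\sum_{b,c,d\in A}F(cd/b)&=\frac1{p-1}\sum_\chi S_F(\chi)S(\chi)\overline{S(\chi)}^{\,2}\\
&\le\frac{4N|A|^3}{p-1}+\|S_F\|_*\,E^\times(A)^{3/4}.
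\end{align*}
If the first term is the larger one, we are done. Otherwise $E^\times(A)\le16\|S_F\|_*^4$, and Proposition \ref{square} applies.
\end{proof}

\subsection{The upper bound on the real line}
Fix $\frac12<s<1$. Let $\mu$ be a probability measure on a compact set $A\subset[1,2]$, with $\mu(I)\lesssim|I|^s$ for all intervals $I$. For independent $b,c,d$ with law $\mu$, let $\varpi$, $\nu$ and $\gamma$ be the laws of $cd$, $c/b$ and $cd/b$. For $R\ge1$, define
\[
E(R)=R\,\mu^4\{(a,b,c,d):|ab-cd|\le1/R\},\qquad\rho=\limsup_{R\to\infty}\frac{\log E(R)}{\log R}\in[0,1].
\]
By Cauchy--Schwarz, changing $R$ by a bounded factor changes $E(R)$ by a bounded factor. In particular,
\begin{equation}\label{eq:nu}
(\nu\times\nu)\{|r-r'|\le1/R\}\lesssim E(R)/R.
\end{equation}

We will use a standard inequality. If $m$ is a finite measure, $|g|\le1$ and $I$ is an interval, then
\[
\int_I|\widehat{gm}|^2\lesssim|I|\,(m\times m)\{|x-y|\le1/|I|\}.
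\]
To prove it, majorize $1_I$ by a nonnegative function with integral $\lesssim|I|$ and Fourier support in $[-1/|I|,1/|I|]$. We apply it to $\varpi$, to $\mu$ and to $x\,d\mu(x)$. Since $\sup_{[j,j+1]}|h|^2\lesssim\int_j^{j+1}(|h|^2+|h'|^2)$, we get, for $|I|\ge1$,
\begin{equation}\label{eq:local}
\int_{|\eta|\le2R}|\hat\varpi|^2\lesssim E(R),\qquad\sum_{j\in I\cap\Z}m_j^2\lesssim|I|^{1-s},\qquad\text{where }m_j=\sup_{[j,j+1]}|\hat\mu|.
\end{equation}
Put $\theta=\max(0,(3\rho+1-2s)/4)$.

\begin{lemma}\label{sparse}
Let $T\ge2$, and let $X\subset\Z\cap[-2T,2T]$ satisfy $|X\cap I|\lesssim|I|^{1-s}$ for all intervals with $|I|\ge1$. Suppose $\hat f$ is supported in $X+[0,1]$ and $\|\hat f\|_{L^2[j,j+1]}\le1$ for all $j\in X$. Then $\int|f|^2d\gamma\lesssim T^{\theta+\eps}|X|$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Let $F=|f|^2$. We have $\int F\,d\gamma\le\int|\hat F||\hat\gamma|$, and $|\hat F(\zeta)|$ is at most the number of pairs $(j,j')\in X^2$ with $|j-j'-\zeta|\le1$. The range $|\zeta|\le8$ contributes $\lesssim|X|$.

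Fix a dyadic $R$ with $8\le R\lesssim T$. For $h\in\Z$, let $X_h=X\cap[3Rh,3R(h+2)]$. For $R\le|\zeta|\le2R$, let $G_h(\zeta)$ count the above pairs that lie in $X_h^2$, and put $G_h=0$ elsewhere. Then $|\hat F|\le\sum_hG_h$ on this range, and $\sum_h|X_h|\lesssim|X|$. So it suffices to show that
\begin{equation}\label{eq:band}
\int G_h|\hat\gamma|\lesssim E(R)^{3/4}R^{(1-2s)/4+\eps}|X_h|.
\end{equation}
Since $\hat\gamma(\zeta)=\int\hat\varpi(\zeta/b)\,d\mu(b)$, a change of variables, Cauchy--Schwarz and \eqref{eq:local} give
\begin{equation}\label{eq:CS}
\Big(\int G_h|\hat\gamma|\Big)^2\lesssim E(R)\iiint G_h(b\eta)G_h(b'\eta)\,d\eta\,d\mu(b)\,d\mu(b').
\end{equation}

Let $Y\subset[0,1]^2$ be $X_h\times X_h$ after translation and rescaling by $\delta=1/(6R)$. Put $t=2-2s$. For an $a\times b$ rectangle with $\delta\le a\le b$, one of the coordinate projections has image of length $\lesssim b$ and fibers of length $\lesssim a$. So $Y$ is a rectangular $(\delta,t,O(1))$-set. We define long pairs with $c=\frac1{12}$.

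The $\eta$-integral in \eqref{eq:CS} is bounded by a constant times the number of long pairs in $Y$ whose slope is within $6/R$ of $b'/b$. Partition $[\frac12,2]$ into intervals $I$ of length $1/R$. Let $k(z,I)$ be the number of $z'\in Y$ such that $(z,z')$ is long and has slope within $6/R$ of $I$. Proposition \ref{triples} gives $\sum_{z,I}k(z,I)^2\lesssim R^{t+\eps}|Y|$. By Cauchy--Schwarz and \eqref{eq:nu}, the triple integral in \eqref{eq:CS} is at most a constant times
\begin{align*}
\sum_I\nu(I)\sum_{z\in Y}k(z,I)&\le\Big(\sum_I\nu(I)^2\Big)^{1/2}\Big(|Y|\sum_{z,I}k(z,I)^2\Big)^{1/2}\\
&\lesssim E(R)^{1/2}R^{(t-1+\eps)/2}|X_h|^2.
\end{align*}
This proves \eqref{eq:band}.
\end{proof}

\begin{theorem}\label{realenergy}
If $A+A$ or $A-A$ has upper box dimension at most $\sigma$, then $\rho\le\sigma-s+\theta$.
\end{theorem}

\begin{proof}
We treat $A+A$; for $A-A$, replace $x+a$ by $x-a$ below. Fix a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-2,2]$ and with $\hat\phi$ supported in $[-1,1]$. Given $T\ge2$, let $\{y_i\}$ be a maximal $1/T$-separated subset of $A+A$. Put
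\[
u(x)=\sum_i\phi(T(x-y_i)),\qquad f(x)=\int u(x+a)\,d\mu(a).
\]
Then $\|u\|_2^2\lesssim T^{\sigma-1+\eps}$, and $f\ge1$ on the $1/T$-neighborhood of $A$. Hence
\begin{equation}\label{eq:ET}
E(T)\le T\int\mu([x-1/T,x+1/T])\,d\gamma(x)\lesssim T^{1-s}\int|f|^2d\gamma.
\end{equation}

We have $|\hat f|=|\hat u||\hat\mu|$, and $\hat u$ is supported in $[-T,T]$. With $u_j=\|\hat u\|_{L^2[j,j+1]}$, this gives $\|\hat f\|_{L^2[j,j+1]}\le u_jm_j$. The $O(T)$ intervals $[j,j+1]$ with $m_j\le1/T$ or $u_j\le\|u\|_2/T$ contribute $O(\|u\|_2)$ to $f$ at every point. Divide the remaining indices into $O(\log^2T)$ sets $X$ on which $m_j\sim\alpha$ and $u_j\sim\beta$, where $\alpha\le1$. Note that $\beta^2|X|\lesssim\|u\|_2^2$.

For such an $X$, \eqref{eq:local} gives $|X\cap I|\lesssim\alpha^{-2}|I|^{1-s}$. Put $q=\lceil\alpha^{-2}\rceil$, and split $X$ into $q$ classes $X^{(l)}$ by taking every $q$th element in increasing order. Each class satisfies the hypothesis of Lemma \ref{sparse}. Let $f_l$ be the part of $f$ with frequencies in $X^{(l)}+[0,1]$. Then
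\[
\int\Big|\sum_lf_l\Big|^2d\gamma\le q\sum_l\int|f_l|^2d\gamma\lesssim q\alpha^2\beta^2|X|\,T^{\theta+\eps}\lesssim T^{\theta+\eps}\|u\|_2^2.
\]
Summing over the sets $X$ and using \eqref{eq:ET}, we get $E(T)\lesssim T^{\sigma-s+\theta+3\eps}$ for every $\eps>0$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{energy}, \ref{real}, and Corollary \ref{cor:BW}}
In each range where we claim sharpness, the relevant term of the bound is the one attained in Section 2. It remains to prove the bounds.

\begin{proof}[Proof of Theorem \ref{energy}]
By \eqref{eq:N}, we have $N(A)\le L$ and $\log(2N(A))\lesssim\log n$. Now apply Theorem \ref{capacity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Cauchy--Schwarz, both $|AA|$ and $|A/A|$ are at least $n^4/E^\times(A)$. So \eqref{eq:tradeoff} follows from Theorem \ref{energy}. For $M=\max(|A+A|,|AA|)$, it gives $M^3\gtrsim n^4/\log^3n$ or $M^2\gtrsim pn$. This is \eqref{eq:max}.
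\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BW}]
Put $M=\min(n^{4/3}/\log n,(pn)^{1/2})$. Call $w:A\to[0,1]$ admissible if
\[
E^+(w)^{1/4}\le M^{-1/4}\sum_aw(a).
\]
The admissible functions form a compact set containing $0$, so we may choose one that maximizes $\sum_aw(a)$. Let $B=\{a:w(a)>\frac12\}$ and $C=A\setminus B$. Then $E^+(B)\le E^+(2w)\le16n^4/M$, which is the required bound for $B$.

Suppose $C$ is nonempty and $N(C)\ge M$. Then some probability measure $w'$ on $C$ has $E^+(w')\le1/M$. Since $E^+(\cdot)^{1/4}$ satisfies the triangle inequality, $w+w'/2$ is admissible. This contradicts the choice of $w$. So $C$ is empty or $N(C)<M$, and Theorem \ref{capacity} gives
\[
E^\times(C)\lesssim M^2\log^3n+Mn^3/p\le n^{8/3}\log n+n^{7/2}p^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
The bound is continuous in $s$, so we may assume $\frac12<s<\dim_HA$. Multiply $A$ by a nonzero constant and pass to a compact subset. By Frostman's lemma, we may then assume that $A\subset[1,2]$ carries a measure $\mu$ as in Section 4.3. Theorem \ref{realenergy} gives
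\[
\rho\le\sigma-s+\max\Big(0,\frac{3\rho+1-2s}4\Big),\qquad\text{so}\qquad1-\rho\ge\min(1+s-\sigma,\ 6s-4\sigma).
\]
By the definition of $\rho$ and \eqref{eq:nu}, the measures $\varpi$ and $\nu$ have finite $\alpha$-dimensional Riesz energy for every $\alpha<1-\rho$. They are supported on $AA$ and $A/A$, so both sets have Hausdorff dimension at least $1-\rho$.
\end{proof}

\section{Appendix}
Theorem \ref{ST} is not new. We use it for sets of all sizes and with no loss in $p$, so we include a proof. It uses the polynomial method, as in \cite{Lew,MX}.

\begin{proof}[Proof of Theorem \ref{ST}]
Vertical lines contribute at most $m$ incidences, so let the lines be $y=a_ix+b_i$. Assume $m,M\ge1$, and put
\[
d=\big\lceil\max\big(2M/p,\ (M^2/m)^{1/3}\big)\big\rceil,\qquad D=\lfloor M/d\rfloor<p.
\]
It is enough to bound the number of incidences by $O(dm+M+M(m/d)^{1/2})$.

Let $K=\F_p(x)$, and represent the $i$th line by $q_i=(a_ix+b_i,a_i)\in K^2$. Since $(D+1)(d+1)>M$, some nonzero $Q\in K[Y,Z]$ with $\deg_YQ\le D$ and $\deg_ZQ\le d$ vanishes at every $q_i$. We may take $Q$ squarefree. Extend $d/dx$ to a derivation $\partial$ of $K[Y,Z]$ by $\partial Y=Z$ and $\partial Z=0$. Then $G(q_i)=0$ implies $(\partial G)(q_i)=0$. Call an irreducible factor $G$ of $Q$ \emph{invariant} if it divides $\partial G$.

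\textbf{Step 1: invariant factors.} Put $B=Y-xZ$, so that $\partial B=0$. Write an invariant factor as $G=\tilde G(B,Z)$, scaled so that one coefficient of $\tilde G$ is $1$. In these variables $\partial$ only differentiates the coefficients. So $\partial G$ is a scalar multiple of $G$, and the coefficient $1$ shows that the scalar is $0$. Thus $\tilde G$ has coefficients in $\F_p(x^p)$.

Let $\tilde G$ have total degree $e$ and leading form $\tilde G_e$. The coefficient of $Z^e$ in $G(Y,Z)$ is $\tilde G_e(-x,1)$. This is nonzero, because $x$ has degree $p$ over $\F_p(x^p)$ and $\deg_B\tilde G\le D<p$. Hence $e=\deg_ZG$, and these degrees sum to at most $d$ over all invariant factors.

The lines through a point $(x_0,y_0)$ satisfy $b_i+x_0a_i=y_0$. At most $e$ of them satisfy $\tilde G(b_i,a_i)=0$, unless $\tilde G$ is a scalar multiple of $B+x_0Z-y_0$. For each $G$, this exception occurs for at most one point. So the lines on which some invariant factor vanishes contribute at most $dm+M$ incidences.

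\textbf{Step 2: interpolation.} Suppose $M'\ge1$ lines remain. Their points $q_i$ are common zeros of $Q'$ and $\partial Q'$, where $Q'$ is the product of the factors that are not invariant. These two polynomials are coprime. Homogenized with their exact bidegrees, they define a finite complete intersection $\Gamma\subset\mathbb P^1\times\mathbb P^1$ over $K$.

Twist the Koszul resolution of the ideal sheaf of $\Gamma$ by the sum of the two bidegrees. Every line bundle in the resolution then has nonnegative bidegree, so the twisted ideal sheaf has $H^1=0$. It follows that polynomials with $\deg_Y\le2D$ and $\deg_Z\le2d+1$ take arbitrary prescribed values at the remaining $q_i$. So there are $M'$ pairs $(j,l)$ with $j\le2D$ and $l\le2d+1$ such that
\[
\Phi(x)=\det\big((a_ix+b_i)^ja_i^l\big)_{i,(j,l)}\ne0.
\]
Clearly $\deg\Phi\le2DM$.

\textbf{Step 3: counting zeros.} Suppose $r$ of the remaining lines pass through $(x_0,y_0)$. Their rows are the values of the vector $\big((y_0+a(x-x_0))^ja^l\big)_{(j,l)}$ at $r$ distinct slopes $a$. Replace these rows by their divided differences in $a$ of orders $0,\dots,r-1$. This multiplies $\Phi$ by a nonzero constant.

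The coefficient of $(x-x_0)^h$ in the vector has degree at most $h+2d+1$ in $a$. So the divided difference of order $k>2d+1$ is divisible by $(x-x_0)^{k-2d-1}$. Distinct points with the same $x_0$ use disjoint sets of rows. Summing over our $m$ points, we obtain
\[
\tfrac12\sum\max(r-2d-2,0)^2\le\deg\Phi\le2M^2/d.
\]
By Cauchy--Schwarz, the remaining lines contribute at most $(2d+2)m+2M(m/d)^{1/2}$ incidences.
\end{proof}

\begin{thebibliography}{OWY}

\bibitem[BKT]{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004).

\bibitem[BW]{BW} A. Balog and T. D. Wooley, \emph{A low-energy decomposition theorem}, Q. J. Math. 68 (2017).

\bibitem[CO]{CO} A. Cushman and W. O'Regan, \emph{A note on the sum-product problem for fractal sets}, arXiv:2604.21949.

\bibitem[DO1]{DO1} C. Demeter and W. O'Regan, \emph{Incidence estimates for quasi-product sets and applications}, arXiv:2511.15899.

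\bibitem[DO2]{DO2} C. Demeter and W. O'Regan, \emph{Three-ends Furstenberg estimates and approximate rectangles}, arXiv:2611.17293.

\bibitem[El]{El} G. Elekes, \emph{On the number of sums and products}, Acta Arith. 81 (1997).

\bibitem[ER]{ER} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. 40 (2003).

\bibitem[FR]{FR} Y. Fu and K. Ren, \emph{Incidence estimates for $\alpha$-dimensional tubes and $\beta$-dimensional balls in $\R^2$}, arXiv:2111.05093.

\bibitem[Ga]{Ga} M. Z. Garaev, \emph{The sum-product estimate for large subsets of prime fields}, Proc. Amer. Math. Soc. 136 (2008).

\bibitem[KR]{KR} S. V. Konyagin and M. Rudnev, \emph{On new sum-product-type estimates}, SIAM J. Discrete Math. 27 (2013).

\bibitem[KS]{KS} S. V. Konyagin and I. D. Shkredov, \emph{On sum sets of sets having small product set}, Proc. Steklov Inst. Math. 290 (2015).

\bibitem[Lew]{Lew} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, preprint, 2026.

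\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[MRS]{MRS} B. Murphy, O. Roche-Newton and I. D. Shkredov, \emph{Variations on the sum-product problem}, SIAM J. Discrete Math. 29 (2015).

\bibitem[MS]{MS} A. Mohammadi and S. Stevens, \emph{Attaining the exponent $5/4$ for the sum-product problem in finite fields}, Int. Math. Res. Not. (2023).

\bibitem[MX]{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem[OS]{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem[OWY]{OWY} W. O'Regan, S. Wu and G. Yi, \emph{Two-ends Furstenberg inequality for transversal families and applications to Fourier decay}, arXiv:2607.08461.

\bibitem[RR]{RR} O. Roche-Newton and M. Rudnev, \emph{On the Minkowski distances and products of sum sets}, Israel J. Math. 209 (2015).

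\bibitem[RRS]{RRS} O. Roche-Newton, M. Rudnev and I. D. Shkredov, \emph{New sum-product type estimates over finite fields}, Adv. Math. 293 (2016).

\bibitem[RSS]{RSS} M. Rudnev, I. D. Shkredov and S. Stevens, \emph{On the energy variant of the sum-product conjecture}, Rev. Mat. Iberoam. 36 (2020).

\bibitem[RW]{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem[Sh]{Sh} I. D. Shkredov, \emph{A short note on the multiplicative energy of the spectrum of a set}, Math. Notes 105 (2019).

\bibitem[So1]{So1} J. Solymosi, \emph{On the number of sums and products}, Bull. London Math. Soc. 37 (2005).

\bibitem[So2]{So2} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009).

\end{thebibliography}

\end{document}
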